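\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}
\newtheorem*{question}{Question}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Counting progressions of unlike powers]{Counting progressions of unlike powers and solutions of the Fermat--Catalan equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\varepsilon>0$ there are only $O(\exp((\log H)^\varepsilon))$ non-constant primitive arithmetic progressions of four or more perfect powers with terms bounded by $H$. The exponents are unrestricted. We obtain the same bound for the number of coprime solutions of $x^p+y^q=z^r$ with terms up to $H$, all signatures with $1/p+1/q+1/r<1$ being counted together. The proofs combine the determinant method with Taylor expansions of theta functions of hypergeometric curves and with the Solovay--Kitaev theorem.
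\end{abstract}

\subjclass[2020]{11D41, 11D45, 14H42}
\maketitle

\section{Introduction}

Fermat and Euler knew that a non-constant arithmetic progression of squares has at most three terms. For higher powers with a common exponent, Darmon and Merel \cite{DM} showed that even three terms occur only trivially. The related conjecture of Erd\H os on powers from products of terms in progression was recently proved by Xu \cite{X}, after work of Bennett and Siksek \cite{BS}. All these results rely on a common exponent, and much less is known without one.

Call a progression $(h_0,\ldots,h_{k-1})$ of integers \emph{primitive} if $\gcd(h_0,h_1)=1$. Bruin, Gy\H ory, Hajdu and Tengely \cite{BGHT} asked for a description of the primitive progressions with $h_i=x_i^{l_i}$, $x_i\in\ZZ$, $l_i\ge2$, and expected very few of them to exist once $k\ge4$. They proved finiteness for given $k\ge4$ and bounded $l_i$. Hajdu \cite{H} showed that the ABC conjecture would bound both $k$ and the exponents. Here we consider what can be said unconditionally.

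\begin{question}
How many primitive progressions of at least four perfect powers are there up to a given size, if the exponents are arbitrary?
\end{question}

\begin{theorem}\label{T1}
For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ such that for $H\ge3$ at most
$$C(\varepsilon)\exp\big((\log H)^\varepsilon\big)$$
non-constant primitive arithmetic progressions of length at least four consist of perfect powers of absolute value at most $H$.
\end{theorem}

Any three terms of such a progression satisfy a generalized Fermat equation, and our main result concerns these equations. A triple $(p,q,r)$ of integers greater than $1$ is \emph{hyperbolic} if $1/p+1/q+1/r<1$. For a finite set $S$ of primes, let $\ZZ_S^*$ denote the non-zero integers composed of primes in $S$.

\begin{theorem}\label{T2}
Let $S$ be a finite set of primes, $\varepsilon>0$ and $H\ge3$. There are at most $C(S,\varepsilon)\exp((\log H)^\varepsilon)$ triples $(a,b,c)$ of coprime non-zero integers such that
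\begin{enumerate}
\item[(i)] $a+b=c$ and $|a|,|b|,|c|\le H$,
\item[(ii)] $a=\eta_1x^p$, $b=\eta_2y^q$, $c=\eta_3z^r$ for some $\eta_i\in\ZZ_S^*$, some $x,y,z\in\ZZ$ and some hyperbolic triple $(p,q,r)$.
\end{enumerate}
\end{theorem}

For $S=\emptyset$ this bounds the number of solutions of the Fermat--Catalan equation, and hence the number of possible counterexamples to Beal's conjecture; see \cite{RG} for a survey. Darmon and Granville \cite{DG} proved finiteness for each single signature. Combined with estimates for large exponents, such as those of Browning and Verzobio \cite{BV}, their theorem leads to bounds of the shape $H^{o(1)}$ for all signatures together. We have found no sharper bound in the literature, leaving aside work such as \cite{Z} which depends on Mochizuki's disputed theory.

Both theorems follow from a statement over number fields. We call $0,1,\infty$ the \emph{cusps} of the $t$-line, and put
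$$u_0=t,\qquad u_1=1-t,\qquad u_\infty=1/t.$$
Let $K$ be a number field and $S$ a finite set of its prime ideals. We say that $t\in K\setminus\{0,1\}$ has \emph{type} $(l_0,l_1,l_\infty)$ if $l_c$ divides $\ord_{\mathfrak p}u_c$ whenever $\mathfrak p\notin S$ and $\ord_{\mathfrak p}u_c>0$. Write $\hgt$ for the absolute logarithmic height.

\begin{theorem}\label{T3}
For $\varepsilon>0$ and $B\ge1$, at most $C(K,S,\varepsilon)\exp(B^\varepsilon)$ elements $t\in K$ with $\hgt(t)\le B$ have some hyperbolic type.
\end{theorem}

The determinant method \cite{HB} works best for points of small height on a variety of large degree. Ellenberg, Lawrence and Venkatesh \cite{ELV} raise the degree by lifting points to unramified covers; see also \cite{BM}, \cite{Ch}. In our problem the exponents may be as large as $B$, and the available bounds for the number of twists of such covers are then far too large.

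We therefore lift the points in another way. To each $t$ we attach lattices of rank two and bounded covolume, and we choose a short vector in each. These lattices are fibres of unitary summands in the cohomology of hypergeometric curves. Such curves are familiar from \cite{DeM} and, for generalized Fermat equations, from \cite{D2}. The main step, Lemma 3, extracts from their theta functions polynomials of large degree which take small values at the short vectors. Since the monodromy is dense, these polynomials have large degree on every subvariety that we need to consider.

\medskip
\noindent\textbf{Remark.} The sets in all three theorems are conjecturally finite. We do not prove this, nor do we bound the length of the progressions absolutely. Hyperbolicity cannot be dropped, as Pythagorean triples show, and three-term progressions of squares show that four terms are needed in Theorem~\ref{T1}.

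\section{Auxiliary results}

We fix $K$, $S$ and a positive integer $M$. Unless stated otherwise, implied constants depend only on these, and $B$ is large in terms of them.

Small exponents are covered by the theorem of Darmon and Granville \cite{DG}, which rests on Faltings' theorem. For the number field version see \cite{D1}.

\begin{known}
Only finitely many $t\in K$ have a given hyperbolic type.
\end{known}

Next is the Solovay--Kitaev theorem. The proof for one factor in \cite{DN} applies coordinatewise to a product with the maximum metric.

\begin{known}
There is $\eta_0>0$ with the following property. If a subset of $SO(3)^M$ is closed under inversion and $\eta_0$-dense, then for $0<\eta<1/2$ the products of $O((\log 1/\eta)^4)$ of its elements are $\eta$-dense.
\end{known}

We also need the relation between Sato's tau function and Riemann's theta function. Let $P$ be a point on a compact Riemann surface of genus $g\ge1$, with local coordinate $z$. Let $w_i=z^{-m_i}+\cdots$, where $0=m_1<m_2<\cdots$, be a basis of the meromorphic functions regular outside $P$. The numbers $\lambda_i=g+i-1-m_i$ form a partition $\lambda$ with at most $g$ parts, and $|\lambda|\le g^2$. Put
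$$\Omega=z^gw_1\wedge\cdots\wedge z^gw_n.$$
For a partition $\mu$, let $\langle\mu|\cdot\rangle$ denote the coefficient of $z^{\mu_1}\wedge z^{\mu_2-1}\wedge\cdots\wedge z^{\mu_n-n+1}$. Define
$$\tau(T_1,T_2,\ldots)=\sum_\mu\langle\mu|\Omega\rangle\, s_\mu,$$
where the Schur function $s_\mu$ is written in terms of the power sums $jT_j$. Each coefficient is independent of $n\ge\max(g,|\mu|)$.

For a Laurent series $f$, let $J_f$ be the derivation of the exterior power induced by multiplication by $f$. By the Murnaghan--Nakayama rule, applying $\partial/\partial T_j$ to $\tau$ amounts to applying $J_{z^{-j}}$ to $\Omega$, for large $n$. Finally, let $\varphi_j$ be the functional that sends a holomorphic differential to its coefficient of $z^{j-1}dz$. The following is in \cite[\S9]{SW} and \cite[\S6]{N}.

\begin{known}
Let $\theta[\delta]$ be the theta function whose characteristic corresponds to the divisor $(g-1)P$. Then
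$$\tau=C'e^{Q'}\,\theta[\delta]\Big(\sum T_j\varphi_j\Big),$$
where $C'\ne0$ is a constant and $Q'$ consists of linear and quadratic terms in the $T_j$.
\end{known}

We now introduce the objects used in the lemmas. Fix $M$ disjoint closed intervals of positive length in $[0.42,0.49]$. Fix a prime $r_0\ge7$ such that each of them has length at least $1/r_0$. A triple $(p,q,r)$ is \emph{reduced} if $r\ge r_0$ is prime and either $(p,q)=(2,4)$, or $p\le q\le r$ are primes with $q\ge3$.

For the rest of this section let $(p,q,r)$ be reduced, with $r\ll B$. Choose
$$\alpha_0\in[\tfrac13,\tfrac12]\cap\tfrac1p\ZZ,\qquad
\alpha_1\in[\tfrac14,\tfrac25]\cap\tfrac1q\ZZ,$$
and one number $\alpha_\infty\in\frac1r\ZZ$ in each of the $M$ intervals. This gives $M$ triples $\alpha=(\alpha_0,\alpha_1,\alpha_\infty)$. With $\sigma=(\alpha_0+\alpha_1+\alpha_\infty)/2$, each of them satisfies
\begin{equation}\label{tri}
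\tfrac12<\sigma<1,\qquad 0<\sigma-\alpha_c<\tfrac12\quad(c=0,1,\infty).
\end{equation}

Fix one such triple. For $v=(X,Y)$ put
$$(L_0,L_0')=(Y,X),\qquad (L_1,L_1')=(Y-X,X),\qquad (L_\infty,L_\infty')=(X,Y),$$
and
\begin{equation}\label{norm}
|v|_c=\max\big(|L_c|\,|u_c|^{-\alpha_c/2},\ |L'_c|\,|u_c|^{\alpha_c/2}\big).
\end{equation}
By a \emph{form} we mean a non-zero $F\in\CC[t,X,Y]$ that is homogeneous in $X,Y$. Its \emph{degree} is its degree in $X,Y$. Let $\ord_cF$ be the least value of $n+\alpha_c(i-j)/2$ among the monomials $u_c^nL_c^iL_c'^j$ occurring in $F$. The \emph{weight} of $F$ is
$$\wt F=-\ord_0F-\ord_1F-\ord_\infty F\ \in\ \tfrac1{2pqr}\ZZ.$$
It is additive on products. These definitions extend in the obvious way to forms in $M$ pairs of variables, the $i$-th pair being given the $i$-th triple $\alpha$. Put $U=\CC\setminus\{0,1\}$.

\begin{lemma}
For each triple $\alpha$ there is a flat Hermitian metric $\|\cdot\|_t$ on the trivial holomorphic bundle $U\times\CC^2$ such that $\|v\|_t\asymp|v|_c$ near each cusp $c$, with constants depending on $\alpha$. Its projective monodromy around $c$ is a rotation through the angle $2\pi\alpha_c$.
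\end{lemma}

\begin{proof}
Put $\nu_c=\sigma-\alpha_c$ and $\nu=1-\sigma$. These four numbers are positive, their sum is $1$, and $1-\nu-\nu_c=\alpha_c$. Write $\nu_\infty=\kappa/N$ in lowest terms, so that $N\mid 2pqr$.

We claim that $p$ and $q$ divide $N$. In $2\nu_\infty=\alpha_0+\alpha_1-\alpha_\infty$, the terms with a given odd prime denominator have a non-zero sum of absolute value less than $1$. The terms with even denominator, if there are any, have sum $1/2$ or $3/4$. This proves the claim. Since $\nu_0=\alpha_1-\nu_\infty$ and $\nu_1=\alpha_0-\nu_\infty$, all four numbers lie in $\frac1N\ZZ$, and $N\ge3$.

For $t\in U$ let $\mathcal C_t$ be the compact Riemann surface of
$$y^N=x^{N\nu_0}(x-1)^{N\nu_1}(x-t)^{N\nu}.$$
It has genus $g<N$ and a single point $P$ above $x=\infty$. The differentials
$$\omega=\frac{y\,dx}{x(x-1)(x-t)}\qquad\text{and}\qquad x\omega$$
are holomorphic and lie in one eigenspace of the covering group. This eigenspace of $H^1(\mathcal C_t,\CC)$ has dimension two \cite[\S2]{DeM}, so they span it. The $L^2$-norm on it is therefore given by the intersection form, and is flat.

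Integrating separately over the regions $|x|\ll|t|$ and $|x|\gg|t|$, and similarly at the other cusps, we find
$$\|(a+bx)\omega\|\asymp
\begin{cases}
|a|\,|t|^{-\alpha_0}+|b| & (t\to0),\\
|a+b|\,|1-t|^{-\alpha_1}+|b| & (t\to1),\\
|t|^{\nu-1}\big(|a|+|b|\,|t|^{\alpha_\infty}\big) & (t\to\infty).
\end{cases}$$
Regard $v=(X,Y)$ as the functional $(a+bx)\omega\mapsto aX+bY$, with dual norm $\|v\|^*$. Then
\begin{equation}\label{twist}
\|v\|_t=|t|^{-\alpha_0/2}\,|1-t|^{-\alpha_1/2}\,\|v\|^*
\end{equation}
is flat and has the required growth. The two growth exponents at $c$ differ by $\alpha_c$. Hence the eigenvalues of the local monodromy have ratio $e^{\pm2\pi i\alpha_c}$.
\end{proof}

In particular, near a cusp $c$ every form $F$ satisfies
\begin{equation}\label{growth}
\log\sup_{\|v\|_t\le1}|F(t,v)|=\ord_cF\cdot\log|u_c|+O_{F,\alpha}(1),
\end{equation}
and likewise for forms in several pairs of variables. The next lemma says that the weight of a form cannot be very small.

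\begin{lemma}
Let $F$ be a form of degrees $e_1,\ldots,e_M$ in the $M$ pairs of variables, and let $e=\max e_i$. Then $\wt F\ge0$. If $e\ge1$, then $\wt F\gg(\log 2e)^{-8}$.
\end{lemma}

\begin{proof}
Write $F$ in flat orthonormal frames. Its coefficients give a holomorphic map $f$ from the universal cover of $U$ to the Hilbert space $\bigotimes_i\operatorname{Sym}^{e_i}\CC^2$, equivariant under the monodromy. The function $\log\|f\|$ is subharmonic on $U$. By \eqref{growth}, its Riesz measure has total mass $\wt F$. Thus $\wt F\ge0$. From now on let $e\ge1$; we may assume that $\wt F$ is small.

The universal cover is the unit disc. Fix a point $z_0$ in it, and discs $\mathbb D_1\Subset\mathbb D_2$ of radius less than $1$ such that $\mathbb D_1$ contains $z_0$ and its images under two generators of $\pi_1(U)$. By the Riesz decomposition on $\mathbb D_2$, we can multiply $f$ by a nowhere vanishing holomorphic function so that $-\log\|f\|$ becomes a Green potential of mass $O(\wt F)$. Then $\|f\|\le1$. Averaging over $\mathbb D_1$ gives a point $z_1\in\mathbb D_1$ with $\|f(z_1)\|\ge1-O(\wt F)$. Harnack's inequality for $1-\operatorname{Re}\langle f,f(z_1)\rangle$ now shows that $\|f-f(z_1)\|\ll\sqrt{\wt F}$ on $\mathbb D_1$. So the two monodromy generators move the point $[f(z_0)]$ of projective space by $O(\sqrt{\wt F})$.

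We claim that the projective monodromy is dense in $SO(3)^M$. In one factor it is generated by three rotations with product $1$, at most one of which is a half-turn. If they preserved an axis, all three would be rotations about it. Then $\pm\alpha_0\pm\alpha_1\pm\alpha_\infty\in\ZZ$ for some signs, contrary to \eqref{tri}. The rotation at $\infty$ has order greater than $5$, which excludes the polyhedral groups. So the image in each factor is dense. The angles at $\infty$ are distinct, so no automorphism of $SO(3)$ links two factors. The claim follows from Goursat's lemma.

This argument applies to every system of rotations whose angles lie in the prescribed closed intervals, and these systems form a compact set. Hence the words of some length $O(1)$ are $\eta_0$-dense, uniformly in $p,q,r$.

An element of $SO(3)^M$ within $\eta$ of the identity moves points of our projective space by $O(e\eta)$. By Theorem B, every element therefore moves $[f(z_0)]$ by
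$$O\big(e\eta+(\log 1/\eta)^4\sqrt{\wt F}\,\big).$$
But the representation is irreducible of dimension at least two. For a unit vector $\xi$, the mean of $|\langle\gamma\xi,\xi\rangle|^2$ over the group is thus at most $1/2$, so some element moves $[f(z_0)]$ by $\gg1$. Taking for $\eta$ a small multiple of $1/e$ completes the proof.
\end{proof}

We come to the main construction. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

\begin{lemma}
For each triple $\alpha$ there is an irreducible form $F\in\ZZ[t,X,Y]$ whose degree $e$ satisfies $B^{30}\le e\le B^{O(1)}$, such that
$$\wt F\ll B^9,\qquad \deg_tF\ll e,\qquad \log(\operatorname{length}F)\ll e\log B.$$
\end{lemma}

\begin{proof}
We use the curve $\mathcal C_t$ from Lemma 1; note that $N\ll B^3$. At $P$ take the coordinate $z$ with $x=z^{-N}$ and $y=z^{\kappa-N}(1-z^N)^{\nu_1}(1-tz^N)^{\nu}$. Then
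\begin{equation}\label{omega}
x\omega=-Nz^{\kappa-1}(1-z^N)^{\nu_1-1}(1-tz^N)^{\nu-1}dz,\qquad \omega=z^N\cdot x\omega.
\end{equation}
So $\kappa$ and $\kappa+N$ are Weierstrass gaps at $P$.

As the basis $w_i$ we take the functions
$$x^{a+\{b\nu_0\}}(x-1)^{\{b\nu_1\}}(x-t)^{\{b\nu\}}\qquad(a\ge0,\ 0\le b<N),$$
where braces denote fractional parts. Their $\ZZ[t]$-span is a ring. Each has the shape
\begin{equation}\label{basis}
w_i=z^{-m_i}(1-z^N)^{a_i}(1-tz^N)^{b_i},\qquad a_i,b_i\in[0,1)\cap\tfrac1N\ZZ,
\end{equation}
with $m_i$ independent of $t$.

Let $\tau$ be the corresponding tau function, and set $T_j=0$ for $j>N^2$. We call $T_\kappa$ and $T_{\kappa+N}$ the \emph{inner} variables and the others \emph{outer}. Let $\tau_{d,s}$ be the part of $\tau$ of degree $d$ in the inner and $s$ in the outer variables. The functional $T_\kappa\varphi_\kappa+T_{\kappa+N}\varphi_{\kappa+N}$ vanishes on all eigenspaces except that of $\omega$. By \eqref{omega} it corresponds to the vector $v=(X,Y)$ with
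\begin{equation}\label{XY}
X=-NT_{\kappa+N},\qquad Y=-N\big(T_\kappa+(1-\nu_1+(1-\nu)t)T_{\kappa+N}\big).
\end{equation}
By Linnik's theorem, applied to the modulus $N\lceil B^{50}\rceil$, there is a prime $\ell\equiv1\pmod N$ with $B^{50}<\ell\le B^{O(1)}$.

\medskip
\noindent\textbf{A non-zero term of large degree.}
The function $x(x-1)(x-t)/y$ has its only pole at $P$, of order $\kappa+2N$. Multiplying it by a suitable element of $\ZZ[1/N,t,x]$, we obtain a function $f$ with
$$z^{-\kappa\ell}=f+f_1,\qquad f_1=c_1z^{-\kappa-N}+c_0z^{-\kappa}+O(z),\qquad c_0,c_1\in\ZZ[1/N,t].$$
The differential $f\cdot x\omega$ has no residue. By \eqref{omega}, the residue of $z^{-\kappa\ell}\cdot x\omega$, evaluated at $t=0$, is congruent modulo $\ell$ to
$$-N\binom{(\nu_1+\nu_\infty)(\ell-1)}{\nu_\infty(\ell-1)}.$$
This is non-zero modulo $\ell$, because $\nu_1+\nu_\infty<1$. Hence $f_1$ modulo $\ell$ has a pole, of order $\kappa'\in\{\kappa,\kappa+N\}$.

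The operator $J_{z^{-\kappa}}$ is a sum of commuting operators on the tensor factors, so
$$J_{z^{-\kappa}}^{\,\ell}\,\Omega\equiv J_f\Omega+J_{f_1}\Omega\pmod\ell.$$
For $n$ large, $fw_1,\ldots,fw_g$ lie in the span of $w_1,\ldots,w_n$. So $J_f\Omega$ is divisible by $z^gw_1\wedge\cdots\wedge z^gw_g$. Comparing orders in $z$, we see that $\langle\mu|J_f\Omega\rangle=0$ unless $\mu_i\ge\lambda_i$ for all $i$.

On the other hand, $\kappa'$ is a gap. Replacing the first factor $z^g$ by $z^{g-\kappa'}$ in the leading term of $\Omega$ therefore gives a non-zero wedge. It belongs to a partition $\mu$ with $|\mu|=|\lambda|-\kappa'$. Modulo $\ell$, the coefficient $\langle\mu|J_{f_1}\Omega\rangle$ is, up to sign, the leading coefficient of $f_1$. Hence $s_\mu$ occurs in $\partial^\ell\tau/\partial T_\kappa^\ell$.

As $|\mu|<N^2$, there is a pair $(d,s)$ with $s\le N^2$ and
\begin{equation}\label{range}
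\tau_{d,s}\ne0,\qquad d-s\ge\ell-N^2,\qquad d\le\ell+N^2.
\end{equation}
Choose a pair satisfying \eqref{range} with $s$ minimal. Let $\Theta\ne0$ be the coefficient in $\tau_{d,s}$ of some monomial in the outer variables. By \eqref{XY}, $\Theta$ is a form of degree $d\asymp\ell$ with rational coefficients.

\medskip
\noindent\textbf{The size of $\Theta$.}
The coefficient of $z^{Nm}$ in $(1-z^N)^{a_i}(1-tz^N)^{b_i}$ is a polynomial in $t$. It has degree at most $m$, length at most $m+1$ and denominator dividing $N^{2m}$. By \eqref{basis}, $\langle\mu|\Omega\rangle$ therefore vanishes unless $|\mu|=|\lambda|+Nm$ with an integer $m\ge0$. In that case it has degree at most $m$, length at most $(2n)^m$ and denominator dividing $N^{2m}$.

A derivative of $\tau$ of order $d+s$ at the origin is a signed sum of at most $n^{d+s}$ such coefficients. For the derivatives that occur in $\tau_{d,s}$ we have $m\le2d+N^3$, and we may take $n\ll Nd$. After the substitution \eqref{XY} and clearing of denominators, $\Theta$ thus has degree $O(d)$ in $t$ and length $\exp(O(d\log B))$.

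\medskip
\noindent\textbf{The weight of $\Theta$.}
In this step the implied constants may depend on everything except $t$ and $v$. Let $\Pi$ be a period matrix of $\mathcal C_t$, and let $A$ be the vector of values of $\sum T_j\varphi_j$ on the normalized differentials. Put
$$\vartheta=(\det\im\Pi)^{1/4}\exp\Big(\frac\pi2A^{\mathsf T}(\im\Pi)^{-1}A\Big)\,\theta[\delta](A).$$
Then
\begin{equation}\label{theta}
|\vartheta|=\|\theta\|(\delta+A)\,\exp\big(\tfrac\pi2\|A\|^{*2}\big),
\end{equation}
where $\|\theta\|$ is the usual intrinsic norm of the theta function on $\operatorname{Pic}^{g-1}\mathcal C_t$. By Theorem C,
$$\tau=C(t)\,e^Q\,\vartheta,\qquad C(t)=C'(t)(\det\im\Pi)^{-1/4},$$
where $Q$ has only linear and quadratic terms.

Let $\zeta=e^{2\pi i/N}$. The substitution $T_j\mapsto\zeta^jT_j$ multiplies $\tau$ by $\zeta^{|\lambda|}$. It is induced by an automorphism of $\mathcal C_t$ that fixes $P$, so by \eqref{theta} it preserves $|\vartheta|$. Hence it preserves $Q$. Since $\zeta^\kappa\ne1$ and $\zeta^{2\kappa}\ne1$, every monomial of $Q$ contains an outer variable. So in every monomial of $e^{-Q}$ the inner degree is at most the outer degree. By the minimality of $s$ in \eqref{range}, the $(d,s)$-part of $e^{-Q}\tau=C(t)\vartheta$ is exactly $\tau_{d,s}$.

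Put $R=\max(1,|t|)$. The coordinate $z$ is valid on the disc $|z|<R^{-1/N}$, so $\|\varphi_j\|^*\ll R^{j/N}$. Cauchy's inequality and \eqref{theta} now give
\begin{equation}\label{cauchy}
|\Theta(t,v)|\ll|C(t)|\cdot\sup\|\theta\|\cdot R^{sN}\,(\|v\|^*)^d.
\end{equation}
For Siegel-reduced $\Pi$ we have $\sup\|\theta\|\ll(\det\im\Pi)^{1/4}$, and periods grow at most logarithmically at a cusp. Hence $\log\sup\|\theta\|\le O(\log\log|1/u_c|)$ near $c$.

It remains to control $C(t)$. The divisor of $dx$ is supported on the ramification points, so $(2g-2)P$ differs from the canonical class by a torsion class. Thus $\delta$ is rational and locally constant, and $\theta[\delta]$ depends holomorphically on $t$. By Riemann's singularity theorem, its multiplicity at the origin is $h^0((g-1)P)$, which does not depend on $t$. Comparing the terms of lowest degree in Theorem C, we see that $C'(t)$ is locally holomorphic and nowhere zero.

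Let $G(t)$ be the Gram determinant of the $\varphi_j$, as $j$ runs over the $g$ gaps. These functionals form a holomorphically varying basis. So $G\det\im\Pi$ is locally the squared modulus of a nowhere vanishing holomorphic function. Therefore $\log|C|-\frac14\log G$ is harmonic on $U$. All gaps are less than $2N$, so Hadamard's inequality gives $G\ll R^{4g}$.

Combining this with \eqref{twist}, \eqref{growth} and \eqref{cauchy}, we find a harmonic function $\psi$ on $U$ such that near each cusp
$$\ord_c\Theta\cdot\log|u_c|\le\psi(t)+(sN+g)\log R+O(\log\log|1/u_c|).$$
Average over the circles $|u_c|=\rho$ and add the three inequalities. The sum of the three means of $\psi$ does not depend on $\rho$. Letting $\rho\to0$ we obtain
$$\wt\Theta\le sN+g\le2N^3.$$

\medskip
\noindent\textbf{An irreducible factor.}
Clear the denominators of $\Theta$ and factor it over $\ZZ$. Write $\mathfrak m$ for the logarithmic Mahler measure. The quantity
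$$\frac{\wt F}{N^3}+\frac{\deg_tF}{d}+\frac{\mathfrak m(F)}{d\log B}$$
is additive on products, its three summands are non-negative, and it is $O(1)$ for $\Theta$. So it is $O(e/d)$ for some irreducible factor $F$ of degree $e\ge1$. This gives the three upper bounds in the lemma. By Lemma 2 the weight of $F$ is positive, hence at least $1/(2pqr)$. Therefore $e\gg d/(pqrN^3)\gg B^{38}$.
\end{proof}

Given $F$ as in Lemma 3, put $j=\lceil\sqrt e\,\rceil$, so that
\begin{equation}\label{j}
(2\wt F+3)j\le e/B.
\end{equation}
Let $\mathcal S$ be the set of non-zero polynomials
$$X^aY^b\,\partial_X^{a'}\partial_Y^{b'}F,\qquad a+b=a'+b'\le j.$$
Each is a form of degree $e$, whose order at $c$ is at least $\ord_cF-j$.

Write $F_i,e_i,\mathcal S_i$ for these objects in the case of the $i$-th triple $\alpha$, and put
$$D=e_1\cdots e_M,\qquad W=\lceil(M+1)D/B\rceil.$$
Consider all products of a power $t^m$, $0\le m\le W$, with $D/e_i$ members of $\mathcal S_i$ for every $i$. They define a rational map $\Phi$ from $(\PP^1)^{M+1}$, with coordinates $(t,v_1,\ldots,v_M)$, to a projective space.

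Call $t\in U$ \emph{good} if it is not a zero of any of the discriminants $\Disc F_i\in\ZZ[t]$. These are non-zero, so only $B^{O(1)}$ values are not good. Above a good value, $\partial_XF_i$ and $\partial_YF_i$ have no common zero. Hence $\Phi$ is defined and injective above the good values.

\begin{lemma}
Let $t\in K$ be good and of type $(p,q,r)$, with $\hgt(t)\le B$. Then there are $v_1,\ldots,v_M\in\PP^1(K)$ with $\hgt\Phi(t,v_1,\ldots,v_M)\ll D\log B$.
\end{lemma}

\begin{proof}
We treat one factor at a time. For each place $\mathfrak v$ of $K$, put $d_{\mathfrak v}=[K_{\mathfrak v}:\QQ_{\mathfrak v}]/[K:\QQ]$, and let $c=c(\mathfrak v)$ be a cusp for which $|u_c|_{\mathfrak v}$ is least. Then $|u_c|_{\mathfrak v}\le1$, and for each cusp $c$
\begin{equation}\label{prox}
\sum_{c(\mathfrak v)=c}d_{\mathfrak v}\log|1/u_c|_{\mathfrak v}=\hgt(t)+O(1).
\end{equation}

Consider the conditions
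$$|L_c(v)|_{\mathfrak v}\le R_{\mathfrak v}|u_c|_{\mathfrak v}^{\alpha_c},\qquad |L_c'(v)|_{\mathfrak v}\le R_{\mathfrak v},$$
where $R_{\mathfrak v}=1$ at the finite places and $R_{\mathfrak v}=R$ at the infinite ones. Since $t$ has type $(p,q,r)$, the number $|u_c|_{\mathfrak v}^{\alpha_c}$ lies in the value group at every finite place outside $S$. So these conditions define an adelic convex body of volume
$$\gg\Big(R^2\prod_{\mathfrak v}|u_c|_{\mathfrak v}^{\alpha_cd_{\mathfrak v}}\Big)^{[K:\QQ]}.$$
Choose $R$ so that this is a large constant. Minkowski's theorem then gives a non-zero $v\in K^2$ in the body. If $|v|_{\mathfrak v}$ denotes the norm \eqref{norm} at $\mathfrak v$, then $\sum d_{\mathfrak v}\log|v|_{\mathfrak v}\le O(1)$.

Expand a form $f\in\mathcal S$ in terms of $u_c,L_c,L_c'$. At a finite place this gives
$$|f(t,v)|_{\mathfrak v}\le|u_c|_{\mathfrak v}^{\ord_cF-j}\,|v|_{\mathfrak v}^e.$$
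At an infinite place the same holds with an extra factor $\exp(O(e\log B))$. Since $|\ord_cF|\ll e$, it follows from \eqref{prox} and \eqref{j} that the projective point $(f(t,v))_{f\in\mathcal S}$ has height at most
$$(\wt F+3j)B+O(e\log B)\ll e\log B.$$
Multiply by $D/e$, sum over the factors and add $W\hgt(t)\ll D$. This proves the lemma.
\end{proof}

Degrees of subvarieties of $(\PP^1)^{M+1}$ are taken in the Segre embedding.

\begin{lemma}
Let $Z\subseteq(\PP^1)^{M+1}$ be an irreducible complex variety of dimension $n$ on which $t$ is not constant. The closure of $\Phi(Z)$ has degree $\Delta\ll D^n\deg Z$. Moreover,
$$\Delta\ge D^n/B\quad\text{if }n=M+1,\qquad \Delta\gg D^n(\log B)^{-8}\quad\text{if }n\le M.$$
\end{lemma}

\begin{proof}
The upper bound holds because the coordinates of $\Phi$ have degree $O(D)$ in each factor. For the lower bound we first show that $\mathcal S$ has few base points.

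Let $t_0\in\PP^1(\CC)$. Let $\val$ be a valuation of an algebraically closed field containing $\CC(t)$ that extends the order of vanishing at $t_0$. It determines a lattice in the $(X,Y)$-plane. If $t_0$ is a cusp $c$, this is given by $\val L_c\ge\alpha_c/2$ and $\val L_c'\ge-\alpha_c/2$. Otherwise it is the standard lattice, and we put $\ord_{t_0}F=0$. In both cases $\ord_{t_0}F$ is the least valuation of $F$ on the lattice. Put
$$\delta_{t_0}=\val\Disc F-(2e-2)\ord_{t_0}F.$$
Let $\epsilon_{t_0}=\delta_{t_0}/j+j$ at the cusps, and $\epsilon_{t_0}=\delta_{t_0}/j$ elsewhere. Since $\sum\delta_{t_0}=(2e-2)\wt F$, inequality \eqref{j} gives $\sum\epsilon_{t_0}\le e/B$. We claim that every primitive vector $v$ of the lattice satisfies
\begin{equation}\label{base}
\min_{f\in\mathcal S}\val f(v)\le\ord_{t_0}F+\epsilon_{t_0}.
\end{equation}

Complete $v$ to a basis $v,w$ of the lattice with $\val F(w)=\ord_{t_0}F$. Then $F(v+xw)=F(w)\prod(x-\beta_i)$, and we may order the roots so that $b_i=\val\beta_i$ satisfies $b_1\ge\cdots\ge b_e\ge0$. We have
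$$\delta_{t_0}\ge2\sum_{i\ge2}(i-1)b_i\ge j\Big((j+1)b_{j+1}+\sum_{i>j+1}b_i\Big).$$
Let $m\le j$ be the number of $i$ with $b_i>b_{j+1}$. The coefficient of $x^m$ in $F(v+xw)$ has valuation exactly $\ord_{t_0}F+\sum_{i>m}b_i$, which is at most $\ord_{t_0}F+\delta_{t_0}/j$.

This coefficient is a constant multiple of $(w_X\partial_X+w_Y\partial_Y)^mF(v)$. Divide $w_X$ and $w_Y$ by a coordinate of $v$ of least valuation. The quotients have valuation at least $-1$ at a cusp, and at least $0$ elsewhere. So the coefficient is a linear combination of the values $f(v)$, $f\in\mathcal S$, with multipliers of valuation at least $-j$ or $0$, respectively. This proves \eqref{base}.

Now pull everything back to a finite cover of the $t$-line whose ramification indices above the cusps are divisible by $2pqr$. We divide all intersection numbers by the degree of this cover. On the cover our lattices define $M$ vector bundles, which are unitary flat by Lemma 1. On the fibre product of the corresponding ruled surfaces, let $A_i$ be the class of $\mathcal O(1)$ from the $i$-th factor, and let $E$ be the pull-back of a point of the $t$-line. These classes are nef, and numerically
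$$A_i^2=E^2=0,\qquad A_1\cdots A_ME=1.$$

Pass to a normal model of the pull-back of $Z$ on which each $\mathcal S_i$ defines a morphism. The members of $\mathcal S_i$ are rational sections of $e_iA_i$. The hyperplane class of the morphism is $e_iA_i$ minus the minimum of their divisors. This minimum has no horizontal component. By \eqref{base} it is at most
$$\sum_{t_0}(\ord_{t_0}F_i+\epsilon_{t_0})\,t^*(t_0),$$
which is numerically a multiple of $E$ with coefficient at most $e_i/B$.

The powers of $t$ contribute $WE$. So the hyperplane class of $\Phi$ is numerically the sum of the nef class $D(A_1+\cdots+A_M+E/B)$ and an effective class. If two nef classes differ by an effective class, the larger one has the larger top self-intersection. As $\Phi$ is birational on $Z$, we get
$$\Delta\ge D^n\,(A_1+\cdots+A_M+E/B)^n\cdot Z.$$
For $n=M+1$ this is at least $D^n/B$.

If $n\le M$, choose $n$ of the coordinates $v_i$ such that the projection of $Z$ to $t$ and these coordinates is generically finite. The image is a hypersurface. It is given by an irreducible form $F'$ whose degrees $e_i'$ are not all zero, and its class is $\sum e_i'A_i+(\wt F')E$. By nefness and the projection formula,
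$$\Delta\ge D^n\big(\wt F'+B^{-1}\max e_i'\big).$$
If $\max e_i'\ge B$ we are done. Otherwise Lemma 2 gives $\wt F'\gg(\log B)^{-8}$.
\end{proof}

Our last lemma is a crude form of the determinant method of Heath-Brown \cite{HB}, which Broberg \cite{Br} extended to number fields. Sharper versions are known; see \cite{PS}. We include a proof because we need polynomial dependence on the degree.

\begin{lemma}
Let $V\subseteq\PP^m$ be a geometrically irreducible variety over $K$, of dimension $1\le n\le M+1$ and degree $\Delta\ge2$. Let $b\ge2+\log(m\Delta)$. The points of $V(K)$ of height at most $b$ lie on a hypersurface that does not contain $V$ and has degree at most
$$(\Delta b)^{O(1)}\exp\big(O(b\,\Delta^{-1/n})\big).$$
\end{lemma}

\begin{proof}
Choose $n+1$ linear forms without a common zero on $V$, and one more that separates the points of an unramified fibre of the resulting finite map. The first condition is the non-vanishing of the Chow form, and the second excludes fewer than $\Delta^2$ hyperplanes. So the coefficients can be taken to be integers of size at most $\Delta^2$. These forms map $V$ birationally onto a hypersurface $f=0$ of degree $\Delta$ in $\PP^{n+1}$, and our points to points of height $O(b)$. It suffices to treat these points.

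If they lie on a second hypersurface of degree $\Delta$, we are done. Otherwise Cramer's rule gives $\hgt(f)\le(\Delta b)^{O(1)}$. The singular points are covered by a partial derivative of $f$. By the product formula, each non-singular point has singular reduction at no more than $(\Delta b)^{O(1)}$ primes.

Put $Q=\exp(Cb\Delta^{-1/n})$ with a large constant $C$. Take one prime $\mathfrak p$ above each of the first $(\Delta b)^{O(1)}$ rational primes exceeding $Q$. Each non-singular point then has non-singular reduction at one of them. Sorting the points by this prime and by their reduction gives $(Q\Delta b)^{O(1)}$ classes.

There are $R\asymp\Delta^{n+1}$ monomials of degree $\Delta-1$. Consider the determinant of their values at $R$ points of one class. By Hensel's lemma, the affine coordinates on the class are integral power series in $n$ parameters divisible by $\mathfrak p$. So the determinant has order $\gg R^{1+1/n}$ at $\mathfrak p$. If it is non-zero, the product formula gives $R^{1+1/n}\log Q\ll R\Delta b$, which is false for large $C$.

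Hence each class lies on a hypersurface of degree $\Delta-1$. None of these contains $f=0$, and their union has the required degree.
\end{proof}

\section{Proofs of the Theorems}

We start with Theorem~\ref{T3}, from which the other two are deduced.

\begin{proof}[Proof of Theorem~\ref{T3}]
Choose $M\ge1/\varepsilon$. We may assume that $B$ is large.

We first reduce the exponents. Let $t$ have a hyperbolic type and $\hgt(t)\le B$. At most one exponent of a hyperbolic triple equals $2$, so the triple stays hyperbolic when an exponent is replaced by any integer at least $7$. If $u_c$ has positive order at no prime outside $S$, we replace the exponent at $c$ by $r_0$. Otherwise that exponent is $O(B)$.

Suppose that no exponent has a prime factor at least $r_0$. Then every exponent at least $7$ has a divisor in $[7,7r_0]$. So $t$ has one of finitely many hyperbolic types, and by Theorem A there are $O(1)$ such $t$.

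In the remaining case one exponent is divisible by a prime at least $r_0$. The other two are divisible by two primes not both equal to $2$, or by $2$ and $4$. Permuting the cusps changes heights by $O(1)$, and after doing so $t$ has a reduced type with $r\ll B$. There are $O(B^3)$ such types. Put
$$\Lambda=B^{1/(M+1)}\log B.$$
Since $\Lambda=o(B^\varepsilon)$, it suffices to show that each of these types has $\exp(O(\Lambda))$ elements of height at most $B$.

Fix the type, and discard the $B^{O(1)}$ values of $t$ that are not good. For each remaining $t$ choose one point $(t,v_1,\ldots,v_M)$ as in Lemma 4, and let $\mathcal P$ be the set of these points. We show by descending induction on $n$ that $\mathcal P$ lies in a union of geometrically irreducible varieties of dimension at most $n$ and total degree $\exp(O(\Lambda))$. This is trivial for $n=M+1$, and the case $n=0$ is the desired bound.

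Let $Z$ be one of these varieties, of dimension $n\ge1$. If $t$ is constant on $Z$, then $Z$ contains at most one point of $\mathcal P$. If $Z$ is not defined over $K$, then $\mathcal P\cap Z$ lies in the intersection of $Z$ with a different conjugate. This has smaller dimension and total degree at most $(\deg Z)^2$.

Otherwise we apply Lemma 6 to the closure of $\Phi(Z)$, with $b$ a large multiple of $D\log B$. By Lemma 5 we have $\log(\Delta b)\ll\Lambda$ and
$$b\,\Delta^{-1/n}\ll\max\big(B^{1/(M+1)},(\log B)^8\big)\log B\ll\Lambda.$$
Pulling back by $\Phi$ gives a hypersurface of degree $\exp(O(\Lambda))$ that contains $\mathcal P\cap Z$ but not $Z$. B\'ezout's theorem completes the induction step. There are only $M+1$ steps, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The number $t=a/c$ has type $(p,q,r)$ and height at most $\log H$. It determines $(a,b,c)$ up to sign. Now apply Theorem~\ref{T3} with $K=\QQ$.
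\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let the progression have length $k$ and difference $d\ne0$. Every prime $\ell\le k/2$ divides $d$. Indeed, otherwise two terms differing by $\ell d$ would be multiples of $\ell$, hence of $\ell^2$, which is impossible. So $k\ll\log H$, and all terms are odd. It therefore suffices to count progressions of length four. We may take the exponents $l_0,\ldots,l_3$ to be primes. The greatest common divisor of any two terms divides $3$.

\medskip
\noindent\textbf{Three of the exponents form a hyperbolic triple.}
The corresponding terms satisfy a linear relation with non-zero coefficients of absolute value at most $3$. After removing a common factor we obtain a triple as in Theorem~\ref{T2}, with $S=\{2,3\}$ and $3H$ in place of $H$. This triple and the positions of the three terms determine the progression up to sign. So Theorem~\ref{T2} gives the required bound.

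\medskip
\noindent\textbf{No three exponents form a hyperbolic triple.}
Then either all exponents are at most $5$, or three of them equal $2$ and the fourth is a prime $l\ge7$. By \cite[Theorem 1]{BGHT}, there are only finitely many primitive four-term progressions of powers with bounded exponents. This settles the first possibility.

In the second, the roots of the three squares give a point on a smooth conic through $(1:1:1)$. We parametrize the conic by coprime integers $(u,v)$, of size $H^{O(1)}$. The remaining term then equals $f(u,v)$, up to a rational factor from a fixed finite set. Here $f$ is a quartic form that depends only on the position of that term. The map from the conic to the $(h_0:h_1)$-line is branched only where one of the three squares vanishes. Hence $f$ has four pairwise non-proportional linear factors $f_1,\ldots,f_4$ over its splitting field $K$.

Scale these factors so that $f_1+f_2=f_3$. There is a fixed finite set $S$ of primes of $K$ outside which the numbers $f_i(u,v)$ are integral and pairwise coprime, and their product has order divisible by $l$. So $t=f_1(u,v)/f_3(u,v)$ has the hyperbolic type $(l,l,l)$ and height $O(\log H)$. It determines $(u:v)$, and hence the progression up to sign. Theorem~\ref{T3} now completes the proof.
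\end{proof}

\begin{thebibliography}{BGHT}

\bibitem[BS]{BS} M. A. Bennett and S. Siksek, \emph{A conjecture of Erd\H os, supersingular primes and short character sums}, Ann. of Math. \textbf{191} (2020), 355--392.

\bibitem[Br]{Br} N. Broberg, \emph{A note on a paper by R. Heath-Brown: ``The density of rational points on curves and surfaces''}, J. Reine Angew. Math. \textbf{571} (2004), 159--178.

\bibitem[BV]{BV} T. Browning and M. Verzobio, \emph{Sums of three powerful numbers}, arXiv:2608.24512.

\bibitem[BGHT]{BGHT} N. Bruin, K. Gy\H ory, L. Hajdu and Sz. Tengely, \emph{Arithmetic progressions consisting of unlike powers}, Indag. Math. \textbf{17} (2006), 539--555.

\bibitem[BM]{BM} Y. Brunebarbe and M. Maculan, \emph{Counting integral points of bounded height on varieties with large fundamental group}, arXiv:2205.05436.

\bibitem[Ch]{Ch} K. C. T. Chiu, \emph{Tower of coverings and polylog-size coverings of rational points}, arXiv:2610.06166.

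\bibitem[D1]{D1} H. Darmon, \emph{Faltings plus epsilon, Wiles plus epsilon, and the generalized Fermat equation}, C. R. Math. Rep. Acad. Sci. Canada \textbf{19} (1997), 3--14.

\bibitem[D2]{D2} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. \textbf{102} (2000), 413--449.

\bibitem[DG]{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem[DM]{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. \textbf{490} (1997), 81--100.

\bibitem[DN]{DN} C. M. Dawson and M. A. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. \textbf{6} (2006), 81--95.

\bibitem[DeM]{DeM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

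\bibitem[ELV]{ELV} J. S. Ellenberg, B. Lawrence and A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, arXiv:2109.01043.

\bibitem[H]{H} L. Hajdu, \emph{Perfect powers in arithmetic progression. A note on the inhomogeneous case}, Acta Arith. \textbf{113} (2004), 343--349.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[N]{N} A. Nakayashiki, \emph{Tau function approach to theta functions}, arXiv:1504.01186.

\bibitem[PS]{PS} M. Paredes and R. Sasyk, \emph{Uniform bounds for the number of rational points on varieties over global fields}, arXiv:2101.12174.

\bibitem[RG]{RG} A. Ratcliffe and B. Grechuk, \emph{Generalised Fermat equation: a survey of solved cases}, arXiv:2412.11933.

\bibitem[SW]{SW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES \textbf{61} (1985), 5--65.

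\bibitem[X]{X} S. Xu, \emph{A conjecture of Erd\H os on products of terms in arithmetic progression}, arXiv:2612.26206.

\bibitem[Z]{Z} Z.-P. Zhou, \emph{Inter-universal Teichm\"uller theory and explicit Diophantine results over the rational numbers. I}, arXiv:2503.14510.

\end{thebibliography}

\end{document}
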